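\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=3cm]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\x}{\mathbf{x}}
\newcommand{\y}{\mathbf{y}}
\newcommand{\z}{\mathbf{z}}
\newcommand{\w}{\mathbf{w}}
\newcommand{\uu}{\mathbf{u}}
\newcommand{\cc}{\mathbf{c}}
\newcommand{\bQ}{\mathbf{Q}}
\newcommand{\bt}{\boldsymbol{\vartheta}}
\newcommand{\fd}{\mathfrak{d}}
\newcommand{\fe}{\mathfrak{e}}
\newcommand{\ff}{\mathfrak{f}}
\newcommand{\fl}{\mathfrak{l}}
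\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\N}{\mathrm{N}}
\newcommand{\dif}{\,\mathrm{d}}
\newcommand{\ve}{\varepsilon}
\DeclareMathOperator{\Nm}{Nm}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\re}{Re}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\renewcommand{\tilde}{\widetilde}
\renewcommand{\hat}{\widehat}

\begin{document}
\title[Quadric bundle threefolds over number fields]{Density of rational points on quadric bundle\\ threefolds over number fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We establish the thin set form of the Manin--Peyre conjecture, with a secondary term and a power saving, for every smooth hypersurface of bidegree $(1,2)$ in $\PP^1\times\PP^3$ over every number field.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

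This paper settles the Manin--Peyre conjecture for all smooth threefolds of bidegree $(1,2)$ in $\PP^1\times\PP^3$. Let $k$ be a number field of degree $n$, let $Q_1,Q_2\in k[y_1,\dots,y_4]$ be quadratic forms, and let $V$ be the hypersurface
\begin{equation}\label{eq:V}
x_1Q_1(\y)=x_2Q_2(\y).
\end{equation}
Put $Q_\x=x_1Q_1-x_2Q_2$ and $\Delta(\x)=\det Q_\x$. Our only assumption is that $V$ is smooth. Equivalently, $Q_1=Q_2=0$ is a smooth curve $Z\subset\PP^3$ of genus one, or again, the quartic form $\Delta$ has four distinct roots \cite[Prop.~3.26]{Wit}. Then $V$ is the blow-up of $\PP^3$ along $Z$, with exceptional divisor $E=\PP^1\times Z$, and the fibres $V_x$ over $\PP^1$ are quadrics of rank at least $3$.

An adelic metric on the anticanonical bundle $\OO_V(1,2)$ gives a height of the shape
\[
H(x,y)=H(x)H(y)^2\prod_v h_v(x,y).
\]
Here $H(x)$ and $H(y)$ are the standard heights relative to $k$, and the $h_v:V(k_v)\to\RR_{>0}$ are continuous functions, almost all equal to $1$. We call $H$ a \emph{Lipschitz height} if $h_v$ is Lipschitz for archimedean $v$ and locally constant for finite $v$. The heights defined by sup-norms and by smooth metrics are of this kind.

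The conjecture of Manin \cite{FMT} and Peyre \cite{Peyre} concerns the counting function
\[
N_V(\Omega,B)=\#\{(x,y)\in V(k)\setminus\Omega: H(x,y)\leq B\},
\]
for a suitable thin set $\Omega$. There are two sources of excess points. A rational point of $Z$ produces $\gg B^2$ points on $E$, and a fibre isomorphic to $\PP^1\times\PP^1$ carries $\gg B\log B$ points. We therefore take
\[
\Omega=E(k)\cup\{(x,y)\in V(k):\Delta(\x)\text{ is a square in }k\},
\]
where $0$ counts as a square. This choice goes back to the computations of Elsenhans \cite{Els}. For the geometric theory of exceptional sets see \cite{LST}, and \cite{Gao} for Fano threefolds.

Bonolis, Browning and Huang \cite{BBH} proved that $N_V(\Omega,B)\sim c_VB\log B$ for the sup-norm height in the following situation: $k=\QQ$, the equation is $\sum_iL_i(\x)y_i^2=0$ for primitive integral linear forms $L_i$, and $Z(\RR)=\emptyset$. To our knowledge this is the strongest previous result for the family \eqref{eq:V}. We remove all of these hypotheses and also save a power of $B$.

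\begin{theorem}\label{t:main}
Let $k$ be a number field of degree $n$, let $V\subset\PP^1\times\PP^3$ be a smooth hypersurface of bidegree $(1,2)$ over $k$, and let $H$ be a Lipschitz anticanonical height. Then there is a constant $c_V'$ such that
\[
N_V(\Omega,B)=c_VB\log B+c_V'B+O\big(B^{1-10^{-9}/n}\big),
\]
where $c_V>0$ is Peyre's constant for $V$ and $H$.
\end{theorem}

We have not optimised the exponent, which is presumably far from the truth. By approximation one can pass to arbitrary continuous metrics, and as explained in \cite[\S3]{Peyre} this amounts to equidistribution.

\begin{corollary}\label{c:main}
We have $N_V(\Omega,B)\sim c_VB\log B$ for every adelic metric on the anticanonical bundle. Thus $V(k)\setminus\Omega$ is equidistributed in $V(\mathbf{A}_k)$ for the Tamagawa measure.
\end{corollary}

As an illustration over $\QQ$, consider
\[
x_1(y_2^2-y_1y_4)=x_2(y_3^2+y_1y_2+y_1y_3-y_2y_4).
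\]
Here $16\Delta(\x)=x_2(4x_1^3-4x_1x_2^2+x_2^3)$, so the pencil cannot be diagonalised over $\QQ$. Both $Z$ and the curve $z^2=\Delta(\x)$ are isomorphic to the elliptic curve 37a1, which has rank one. In particular $Z(\QQ)$ is infinite and $\Omega$ is Zariski dense.

The threefolds \eqref{eq:V} make up family 2-25 in the classification of Mori and Mukai \cite{MM}. Every $k$-form of a member of this family that has a rational point is of the shape \eqref{eq:V}, since the two generators of the nef cone are Galois invariant and so descend to $k$. Theorem~\ref{t:main} therefore covers the entire family. The conjecture is also known for flag varieties \cite{FMT}, toric varieties \cite{BT}, compactifications of vector groups \cite{CLT}, and various spherical threefolds over $\QQ$ \cite{BBDG}. None of these results applies to $V$, whose automorphism group is finite. The analogous surfaces in $\PP^1\times\PP^2$ have been studied over $\QQ$ by Heath-Brown and Loughran \cite{HBL}.

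We keep the basic division used in \cite{BBH}, which originates in work of Browning and Heath-Brown \cite{BHB}. When $H(x)$ is small one counts points on the quadrics $V_x$. When $H(x)$ is large one eliminates $x$ and sorts $y$ by the greatest common divisor of $Q_1(\y)$ and $Q_2(\y)$. In \cite{BBH} both asymptotic methods stop at $H(x)=B^{1/4}$, and the gap is closed by delicate upper bounds. We shall make the two ranges overlap. After this, factors of $B^\ve$ do no harm.

The overlap comes from the range of large $H(x)$. The Fourier transform at $\cc$ of the condition $Q_1(\y)\equiv Q_2(\y)\equiv0\bmod\fd$ is essentially a coefficient of the Artin $L$-function of the four points in which the plane $\cc\cdot\y=0$ meets $Z$. We find cancellation in the sum over $\fd$, on average over $\cc$, by raising to a high power and using duality and Rankin--Selberg $L$-functions. This is the large sieve technique of Duke and Kowalski \cite{DK}. Artin coefficients also emerge from Poisson summation in work of Leung and Pandey \cite{LP} on a divisor problem.

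For small $H(x)$ we do not use the circle method. The height zeta function of a smooth quadric is an Eisenstein series \cite{FMT} (see also \cite{KY}), here for $\mathrm{GL}_2$ over $k(\sqrt{\Delta(\x)})$. We write it in terms of Schwartz functions in the manner of Godement, as in \cite{JZ}, and derive an approximate functional equation that is uniform in $x$. Neither square factors of $\Delta(\x)$ nor proximity to a singular fibre cost more than $H(x)^\ve$.

\section{Roadmap of the proof}\label{s:road}

Absolute values are normalised so that the product formula holds. We put $n_v=[k_v:\RR]$ for archimedean $v$. The norm $\|\cdot\|_v$ is the maximum norm for finite $v$, and the $n_v$th power of the Euclidean norm otherwise. Thus $H(y)=\prod_v\|\y\|_v$.

Let $\cD(\cc)$ be the equation of the dual surface of $Z$, which has degree $8$. We fix a finite set $S$ of places, with ring of $S$-integers $\OO$, that is large enough for the following to hold.
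\begin{itemize}
\item $S$ contains the archimedean places, those with $h_v\neq1$, those ramified over $\QQ$, and those above primes less than $100$.
\item $\OO$ is a principal ideal domain containing the coefficients of $Q_1$, $Q_2$ and $\cD$.
\item The discriminant of $\Delta$ is a unit of $\OO$. Hence $Z$ is smooth over $\OO$, and modulo any prime of $\OO$ each quadric in the pencil has rank at least $3$.
\item The section $Z_\cc=Z\cap\{\cc\cdot\y=0\}$ is finite \'etale of degree $4$ over $\OO[\cc,1/\cD(\cc)]$.
\end{itemize}
Write $\bQ=(Q_1,Q_2)$, and measure the distance to $Z$ by
\[
\theta_v(y)=\frac{\|\bQ(\y)\|_v}{\|\y\|_v^2},\qquad \theta_S(y)=\prod_{v\in S}\theta_v(y).
\]
For $y\in\PP^3(k)\setminus Z$ with primitive representative $\y\in\OO^4$, let $\fd(y)$ be the ideal generated by $Q_1(\y)$ and $Q_2(\y)$. The point of $V$ above $y$ has $x=(Q_2(\y):Q_1(\y))$, so that
\begin{equation}\label{eq:Hx}
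H(x)=\frac{H(y)^2\theta_S(y)}{\N\fd(y)}\ll H(y)^2.
\end{equation}
Away from $E$ we regard functions on $V$ as functions of $y$.

Let $\cM(X,Y)$ be the set of $(x,y)\in V(k)\setminus E$ with $X\leq H(x)<2X$ and $H(y)\leq Y$. In Section~\ref{s:upper} we prove the following bound.

\begin{theorem}\label{t:upper}
For $X,Y\geq1$ we have $\#\cM(X,Y)\ll XY^{2+\ve}$. In particular, $V(k)\setminus E$ has $O(B^{1+\ve})$ points of height at most $B$.
\end{theorem}

Next we smooth the problem at a scale $U\geq1$. For archimedean $v$, mollifying $h_v$ gives a smooth function $\tilde h_v\asymp1$ with $\tilde h_v/h_v=1+O(1/U)$, whose derivatives of order $j\geq1$ are $O_j(U^{j-1})$. For finite $v$ put $\tilde h_v=h_v$. Let $\tilde h=\prod_v\tilde h_v$ and let $\tilde H$ be the resulting height. Let $W:[0,\infty)\to[0,1]$ be smooth, equal to $1$ on $[0,1]$ and to $0$ on $[1+1/U,\infty)$, with $W^{(j)}\ll_jU^j$. We also fix a smooth $W_0:[0,\infty)\to[0,1]$ that is $0$ on $[0,1]$ and $1$ on $[2,\infty)$.

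Given a large number $B_0$, we take
\begin{equation}\label{eq:par}
\eta=10^{-7},\qquad T=B_0^{1/4-\eta},\qquad U=B_0^{\eta/(30n)}.
\end{equation}
For $B\in[B_0/2,4B_0]$ we consider
\begin{align*}
N_1(B)&=\sum_{(x,y)\in V(k)\setminus\Omega}W\Big(\frac{\tilde H(x,y)}B\Big)W_0\Big(\frac{H(x)}T\Big),\\
N_2(B)&=\sum_{(x,y)\in V(k)\setminus\Omega}W\Big(\frac{\tilde H(x,y)}B\Big)\Big(1-W_0\Big(\frac{H(x)}T\Big)\Big).
\end{align*}
To describe the leading constant, give $k_v$ the measure that is self-dual for the standard character $\psi=\prod\psi_v$ of $\mathbf{A}_k/k$. Let $\omega_v$ be the measure $\|(y_1,y_2,y_3,1)\|_v^{-4}\dif y_1\dif y_2\dif y_3$ on $\PP^3(k_v)$. Since $Z$ is smooth of codimension $2$, we have
\begin{equation}\label{eq:tube}
\omega_v(\theta_v\leq r)\ll r^2\qquad(r>0).
\end{equation}
Let $\kappa_S$ be the residue at $s=1$ of the zeta function $\zeta_\OO(s)$ of $\OO$, and put
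\begin{equation}\label{eq:c}
\mathfrak{S}=\prod_{\fp}\Big(1-\frac1{\N\fp}\Big)^2\int\frac{\dif\omega_\fp}{\theta_\fp},\qquad
c(h)=\frac{\kappa_S^2\mathfrak{S}}4\prod_{v\in S}\int\frac{\dif\omega_v}{\theta_vh_v}.
\end{equation}
The product $\mathfrak S$ runs over the primes of $\OO$. It is shown to converge in Section~\ref{s:large}, where the next result is proved.

\begin{proposition}\label{p:N1}
There is a number $b_1$, depending on $B_0$ but not on $B$, such that
\[
N_1(B)=c(\tilde h)\Big(\int_0^\infty W\Big)B\log B+b_1B+O(B^{1-\eta+\ve}).
\]
\end{proposition}

The complementary range is dealt with in Section~\ref{s:small}.

\begin{proposition}\label{p:N2}
There is a number $b_2$, depending on $B_0$ but not on $B$, such that
\[
N_2(B)=b_2B+O(B^{1-\eta+\ve}).
\]
\end{proposition}

In Section~\ref{s:final} we deduce Theorem~\ref{t:main} by comparing neighbouring values of $B_0$. Because of the power saving, we never need to evaluate $b_1$ or $b_2$. In particular we do not have to average the singular series of the fibres.

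\subsection*{Notation}
Implied constants may depend on $k,Q_1,Q_2,H,S$ and on the small number $\ve>0$, whose value may change from line to line. We write $a\sim A$ for $A\leq a<2A$. The letters $\fd,\fe,\fl,\fm,\fn$ denote non-zero ideals of $\OO$, and $\fp$ denotes a prime of $\OO$, of norm $q$. On $k_S=\prod_{v\in S}k_v$ we use $|\cdot|_S$, $\|\cdot\|_S$ and $\psi_S$ for the products over $S$, and similarly $\omega_S$. The ring $\OO$ is a self-dual lattice of covolume $1$ in $k_S$.

\section{Preliminary results}\label{s:pre}

\subsection{Standard counting estimates}
By the $S$-unit theorem, if $r_v>0$ and $\prod_{v\in S}r_v\asymp1$, then some $u\in\OO^\times$ has $|u|_v\asymp r_v$ for all $v\in S$. A \emph{box of size $C$} is a set
\[
\cB=\{\cc\in\OO^4\setminus\{\mathbf0\}:\|\cc\|_v\leq C_v\text{ for }v\in S\},\qquad C=\prod_{v\in S}C_v.
\]
It is empty if $C<1$. Otherwise multiplication by a unit carries it to a set of vectors of algebraic integers whose conjugates are all $O(C^{1/n})$. Hence $\#\cB\ll C^4$, and $O(C^3)$ elements of $\cB$ are zeros of $\cD$. Let $\N(\cc)$ be the norm of the ideal generated by the coordinates of $\cc$. Then $\N(\cc)\leq C$ on $\cB$. Since $O(C^4/\N\fm^4)$ elements of $\cB$ are divisible by $\fm$, we have
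\begin{equation}\label{eq:content}
\sum_{\cc\in\cB}\N(\cc)\ll C^4.
\end{equation}

We shall use two classical theorems. The first is due to N\'eron \cite[\S4.5]{Serre}: a fixed curve of genus one over $k$ has $O((\log 2X)^{A})$ rational points of height at most $X$, for some constant $A$. It applies to $Z$ and to $z^2=\Delta(\x)$. The second is due to Cohen \cite[\S13.1]{Serre}: a fixed thin subset of $k^m$ contains $O(X^{(m-1/2)n}\log 2X)$ vectors of algebraic integers whose conjugates all have modulus at most $X$.

\subsection{Plane sections modulo prime powers}
Let $f_\fd$ be the indicator function of those $\y\in\OO^4$ that are primitive modulo $\fd=(d)$ and satisfy $\bQ(\y)\equiv\mathbf0\bmod\fd$. For $\cc\in\OO^4$ put
\[
A_\cc(\fd)=\frac1{\N\fd}\sum_{\y\bmod\fd}f_\fd(\y)\psi_S\Big(\frac{\cc\cdot\y}d\Big),\qquad r_\cc(\fd)=\#Z_\cc(\OO/\fd).
\]
Summing over the unit multiples of each point of $Z(\OO/\fd)$ produces a Ramanujan sum. Each point of $Z$ modulo $\fp^{j-1}$ has $q$ lifts modulo $\fp^j$, for $j\geq2$. Hence $A_\cc$ is multiplicative and
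\begin{equation}\label{eq:A}
A_\cc(\fp)=r_\cc(\fp)-\frac{\#Z(\OO/\fp)}q,\qquad A_\cc(\fp^j)=r_\cc(\fp^j)-r_\cc(\fp^{j-1})\quad(j\geq2).
\end{equation}
The mean value of $f_\fd$ is $\nu(\fd)=A_{\mathbf0}(\fd)/\N\fd^3$. Hasse's bound gives
\begin{equation}\label{eq:nu}
\nu(\fp^j)=q^{-2j}(1+O(q^{-1/2})),\qquad \nu(\fd)\ll\N\fd^{-2+\ve}.
\end{equation}
For a Schwartz--Bruhat function $\Psi$ on $k_S^4$, put $\hat\Psi(\boldsymbol\xi)=\int\Psi(\z)\psi_S(-\boldsymbol\xi\cdot\z)\dif\z$. If $t\in k_S^\times$ and $|t|_S=1/Y$, then Poisson summation gives
\begin{equation}\label{eq:poisson}
\sum_{\y\in\OO^4}f_\fd(\y)\Psi(t\y)=\nu(\fd)Y^4\int\Psi+\frac{Y^4}{\N\fd^3}\sum_{\cc\neq\mathbf0}A_\cc(\fd)\hat\Psi\Big(\frac{\cc}{dt}\Big).
\end{equation}

\begin{lemma}\label{l:A}
Let $\cc\neq\mathbf0$, let $\fp^i\,\|\,\cc$ and let $j\geq1$.
\begin{enumerate}
\item[(i)] If $\fp\nmid\cD(\cc)$, then $A_\cc(\fp)=r_\cc(\fp)-1+O(q^{-1/2})$ and $A_\cc(\fp^j)=0$ for $j\geq2$.
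\item[(ii)] We have $A_\cc(\fp^j)\ll q^{(3j+i)/4}$.
\item[(iii)] We have $\sum_{\N\fd\leq D}|A_\cc(\fd)|\ll D^{1+\ve}\N(\cc)^\ve$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (i) follows from \eqref{eq:A} and Hensel's lemma.

Suppose that $i=0$. Modulo $\fp$, the plane meets $Z$ in at most four points, whose multiplicities $m$ sum to at most $4$. On the residue disc of such a point, Weierstrass preparation expresses $\cc\cdot\y$ as a unit times a monic polynomial of degree $m$ in a local parameter. Such a polynomial is divisible by $\fp^j$ only within distance $q^{-j/m}$ of one of its roots. Hence $r_\cc(\fp^j)\leq4q^{3j/4}$. For general $i$, dividing out $\fp^i$ gives $r_\cc(\fp^j)\leq4q^{i+3(j-i)/4}$ if $j>i$, while $r_\cc(\fp^j)\ll q^j$ always. This proves (ii).

We always have $A_\cc(\fp^j)\ll q^j$. If $i=0$, then $r_\cc(\fp^j)\leq4q^{j-1}$, and so $A_\cc(\fp^j)\ll q^{j-1}$. Thus the Euler factors of $\sum|A_\cc(\fd)|\N\fd^{-1-\ve}$ are $1+O(q^{-1-\ve})$ for $\fp\nmid\cc$ and $O(1)$ for $\fp\mid\cc$. This proves (iii).
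\end{proof}

\subsection{A bilinear estimate}
Put $\delta=1/14400$. The next result improves Lemma~\ref{l:A}(iii) on average.

\begin{lemma}\label{l:bil}
Let $\cB$ be a box of size $C$, where $1\leq C\ll D^2$, and let $|\beta(\fd)|\leq1$. Then
\[
\sum_{\cc\in\cB}\Big|\sum_{\N\fd\leq D}\beta(\fd)A_\cc(\fd)\Big|\ll D^{1+\ve}C^{4-\delta}.
\]
\end{lemma}

\begin{proof}
By Lemma~\ref{l:A}(iii) we may discard the $O(C^3)$ vectors with $\cD(\cc)=0$. For any other $\cc$, write the permutation representation of $\mathrm{Gal}(\bar k/k)$ on $Z_\cc(\bar k)$ as $1\oplus\rho_\cc$. Let $\lambda_\cc$ be the completely multiplicative function with
\[
\lambda_\cc(\fp)=r_\cc(\fp)-1=\operatorname{tr}\rho_\cc(\mathrm{Frob}_\fp)\quad\text{if }\fp\nmid\cD(\cc),
\]
and $\lambda_\cc(\fp)=0$ otherwise. For $N\geq1$ put
\[
\Sigma(\cc,\cc')=\sum_\fn\lambda_\cc(\fn)\lambda_{\cc'}(\fn)e^{-\N\fn/N}.
\]
Since $|\lambda_\cc(\fp)|\leq3$ and $q>100$, we always have $\Sigma(\cc,\cc')\ll N^{1+\ve}$.

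Call $(\cc,\cc')$ \emph{good} if the Galois group is transitive on $Z_\cc(\bar k)\times Z_{\cc'}(\bar k)$. The incidence variety $I=\{(\cc,y)\in\mathbb A^4\times Z:\cc\cdot\y=0\}$ is a vector bundle over $Z$, so $I\times I$ is geometrically irreducible. The pairs that are not good are those over which $I\times I\to\mathbb A^8$ has a reducible fibre, and so they form a thin set \cite[\S9.2]{Serre}. This set is invariant under scaling. By Cohen's theorem it meets $\cB^2$ in $O(C^{15/2+\ve})$ points.

For a good pair we claim that
\begin{equation}\label{eq:corr}
\Sigma(\cc,\cc')\ll N^{3/4}C^{19}.
\end{equation}
By transitivity, $\rho=\rho_\cc\otimes\rho_{\cc'}$ has no trivial constituent. The standard representation of $S_4$ acts by signed permutations on the three vectors $e_1+e_2-e_3-e_4$, $e_1-e_2+e_3-e_4$, $e_1-e_2-e_3+e_4$. So $\rho$ is also a signed permutation representation, and hence a sum of representations induced from characters of order at most $2$. By Frobenius reciprocity these characters are non-trivial. Thus $L(s,\rho)$ is a product of entire Hecke $L$-functions.

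Outside $S$, the representation $\rho$ is tame and ramifies only at divisors of $\cD(\cc)\cD(\cc')$. Within $S$ its conductor is bounded, because a local field of characteristic zero has finitely many extensions of each degree. As $\dim\rho=9$, the conductor has norm $O(C^{144})$. The convexity bound for Hecke $L$-functions \cite{Rad} on the line $\re s=3/4$ is the analytic conductor to the power $1/8+\ve$. Hence $L(s,\rho)\ll C^{18+\ve}|s|^{O(1)}$ on this line. Finally, $\sum\lambda_\cc\lambda_{\cc'}(\fn)\N\fn^{-s}$ is $L(s,\rho)$ times an Euler product that is holomorphic and $O(C^\ve)$ for $\re s\geq3/4$. Mellin inversion now gives \eqref{eq:corr}.

Let $M\gg C^{1/4}$ and $S_\cc=\sum_{\N\fn\leq M}\beta'(\fn)\lambda_\cc(\fn)$, where $|\beta'|\leq1$. Take $N=M^{400}\gg C^{100}$. Complete multiplicativity gives $S_\cc^{400}=\sum_{\N\fn\leq N}b(\fn)\lambda_\cc(\fn)$, where $b(\fn)\ll N^\ve$ does not depend on $\cc$. For suitable $\xi_\cc$ of modulus one, Cauchy's inequality yields
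\begin{align*}
\sum_\cc|S_\cc|^{400}=\sum_{\N\fn\leq N}b(\fn)\sum_\cc\xi_\cc\lambda_\cc(\fn)
&\ll N^{1/2+\ve}\Big(\sum_{\cc,\cc'}|\Sigma(\cc,\cc')|\Big)^{1/2}\\
&\ll N^{1/2+\ve}\big(NC^{15/2}+N^{3/4}C^{27}\big)^{1/2}\ll N^{1+\ve}C^{15/4}.
\end{align*}
By H\"older's inequality,
\begin{equation}\label{eq:holder}
\sum_\cc|S_\cc|\ll M^{1+\ve}C^{4-1/1600}.
\end{equation}

Now write $A_\cc=g_\cc*\lambda_\cc$. If $\fp\nmid\cD(\cc)$, then Lemma~\ref{l:A}(i) gives $g_\cc(\fp)\ll q^{-1/2}$, $g_\cc(\fp^2)\ll1$, and $g_\cc(\fp^j)=0$ for $j\geq3$. If $\fp\mid\cD(\cc)$, then $g_\cc(\fp^j)=A_\cc(\fp^j)$. Thus $g_\cc(\fm)\ll\N\fm^{1+\ve}$, and Lemma~\ref{l:A}(ii) gives
\begin{equation}\label{eq:g}
\sum_\fm|g_\cc(\fm)|\N\fm^{-7/8}\ll C^\ve\N(\cc)^{1/4}.
\end{equation}
The inner sum in the lemma is $\sum_\fm g_\cc(\fm)\sum_{\N\fn\leq D/\N\fm}\beta(\fm\fn)\lambda_\cc(\fn)$. Put $M_0=C^{1/1800}$. For $\N\fm\leq M_0$ we apply \eqref{eq:holder}. For $\N\fm>M_0$ we estimate the sum over $\fn$ trivially and use \eqref{eq:g} and \eqref{eq:content}. The total is
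\[
\ll D^{1+\ve}\big(M_0C^{4-1/1600}+M_0^{-1/8}C^4\big)\ll D^{1+\ve}C^{4-\delta}.\qedhere
\]
\end{proof}

\subsection{A level of distribution beyond $4/3$}
Let $R_v\geq1$ for $v\in S$, and put $R=\prod R_v$. We call a function on $k_S^4$ \emph{$(R_v)$-regular} if it has the following three properties. It is supported in a fixed compact set. For finite $v\in S$ it is invariant under translation by $\{\|\z\|_v\leq1/R_v\}$. Its partial derivatives of orders $j_v\geq0$ at the archimedean places are $O(\prod R_v^{j_v/n_v})$, with constants depending only on the orders.

\begin{proposition}\label{p:level}
Let $D,Y\geq1$ and $R\leq Y^{1/2}$, and let $t\in k_S^\times$ with $|t|_S=1/Y$. For each $\fd$ let $\Psi_\fd$ be $(R_v)$-regular. Then
\[
\sum_{\N\fd\leq D}\Big|\sum_{\y\in\OO^4}f_\fd(\y)\Psi_\fd(t\y)-\nu(\fd)Y^4\int\Psi_\fd\Big|\ll R^4(DY)^\ve D^{2-\delta}Y^\delta.
\]
\end{proposition}

The main terms with $\N\fd\sim D$ have total size about $Y^4/D$. So the estimate is non-trivial for $D$ a little larger than $Y^{4/3}$.

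\begin{proof}
We may restrict to $\N\fd\sim D$. Fix numbers $D_v$ with product $D$, and choose the generators $d$ so that $|d|_v\asymp D_v$ for $v\in S$. We apply \eqref{eq:poisson}. The transform $\hat\Psi_\fd(\boldsymbol\xi)$ vanishes unless $\|\boldsymbol\xi\|_v\ll R_v$ for finite $v\in S$. It is also $O_J(\prod_{v\mid\infty}(1+\|\boldsymbol\xi\|_v/R_v)^{-J})$ for every $J$. With a total error $O(1)$ we may therefore restrict $\cc$ to a box $\cB$, independent of $\fd$, of size
\[
C\asymp R(DY)^\ve D/Y\ll D^2.
\]
We may assume that $C\geq1$. Now
\[
\hat\Psi_\fd\Big(\frac\cc{dt}\Big)=\N\fd^4\int\Psi_\fd(d\z)\psi_S(-\cc\cdot\z/t)\dif\z,
\]
where $\z$ can be confined to a set of measure $O(D^{-4})$ that is independent of $\fd$. For suitable $\xi_\fd$ of modulus one, the remaining contribution is thus at most
\[
Y^4\int\sum_{\cc\in\cB}\Big|\sum_{\N\fd\sim D}\xi_\fd\,\N\fd\,\Psi_\fd(d\z)A_\cc(\fd)\Big|\dif\z\ll Y^4D^{-2+\ve}C^{4-\delta},
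\]
by Lemma~\ref{l:bil}.
\end{proof}

\section{Counting points on the quadric fibres}\label{s:quad}

Throughout this section $x\in\PP^1(k)$ is fixed, with representative $\x$, and $X=H(x)$. All estimates are uniform in $x$. We start with a crude bound in the spirit of \cite[Thm.~2]{HB}, which is valid for every fibre.

\begin{lemma}\label{l:crude}
For $Y\geq 1$, there are $O(X^\ve Y^{2+\ve})$ points $y\in V_x(k)$ with $H(y)\leq Y$.
\end{lemma}

\begin{proof}
Represent $x$ and $y$ by vectors of algebraic integers with conjugates $O(X^{1/n})$ and $O(Y^{1/n})$. After a linear substitution from a fixed finite set, the first two leading principal minors of $Q_\x$ are non-zero. On completing squares the equation becomes $u^2-aw^2=P(y_3,y_4)$. Here $a\neq0$, the linear forms $u,w,y_3,y_4$ are independent, and the binary form $P$ is non-zero because $Q_\x$ has rank at least $3$. All coefficients are algebraic integers with conjugates $O(X^{O(1)})$.

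There are $O(Y)$ pairs $(y_3,y_4)$ with $P=0$, and each gives $O(Y)$ solutions. For each of the $O(Y^2)$ other pairs, $u+w\sqrt a$ is an integer of $k(\sqrt a)$ that divides $P(y_3,y_4)$, and it determines $u$ and $w$. It generates one of $O((XY)^\ve)$ ideals. Each of these has $O((\log 2XY)^{2n})$ generators of the relevant size, because the logarithmic unit lattices of fields of degree at most $2n$ have no short vectors, by Northcott's theorem.
\end{proof}

Our asymptotic formula has an error term controlled by the points of height up to about $X^{3/2}$, through the quantity
\[
\cR(x)=\sum_{y\in V_x(k)}\frac1{H(y)}\min\Big(1,\frac{X^{3/2}}{H(y)}\Big)^5.
\]

\begin{proposition}\label{p:quad}
Let $U\geq1$, and let $\tilde h$ and $W$ be as in Section~\ref{s:road}. Suppose that $\Delta(\x)$ is not a square. Then there is a number $\kappa_x\ll U^{13n}X^{-3/2+\ve}\cR(x)$ such that, for all $Y\geq1$,
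\[
\sum_{y\in V_x(k)}W\Big(\frac{H(y)^2\tilde h(x,y)}{Y^2}\Big)=\kappa_xY^2+O\big(U^{26n}X^\ve Y^{1+\ve}\cR(x)\big).
\]
\end{proposition}

The proof occupies the rest of the section. We may assume that $V_x(k)\neq\emptyset$. Put $K=k(\sqrt{\Delta(\x)})$, and let $\zeta_{K,v}(s)$ be the product of the Euler factors of $\zeta_K(s)$ above a finite place $v$. In local arguments we drop the subscript $v$ from absolute values and norms.

\subsection{Frames and local integrals}
Let $F$ be $k$ or $k_v$. A \emph{frame} over $F$ is a triple $\ff=(L,\mu,\alpha)\in\mathrm{GL}_4(F)\times F^\times\times F^\times$ such that
\[
Q_\x(L\z)=\mu(z_1z_2-z_3^2+\alpha z_4^2).
\]
Frames exist because $Q_\x$ is isotropic, and $\alpha/\Delta(\x)$ is necessarily a square. Thus the algebra $F[\iota]$ with $\iota^2=\alpha$ is isomorphic to $K\otimes F$. We identify it with $F^2$ through the basis $1,\iota$, and write $\Nm$ for its norm. Then $z_1z_2-z_3^2+\alpha z_4^2$ is the determinant of the Hermitian matrix with diagonal entries $z_1,z_2$ and lower left entry $z_3+z_4\iota$. For $\uu\in F[\iota]^2$, the matrix $\uu\uu^*$ has coordinates
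\[
[\uu]=(\Nm u_1,\Nm u_2,z_3,z_4),\qquad\text{where }z_3+z_4\iota=\bar u_1u_2.
\]
Every non-trivial zero of $Q_\x$ can be written $\y=\tau L[\uu]$ with $\tau\in F^\times$. The pair $(\tau,\uu)$ is unique up to replacement by $(\tau/\Nm t,t\uu)$ with $t\in F[\iota]^\times$.

Now let $F=k_v$, and let $\Phi$ be a Schwartz--Bruhat function on $k_v[\iota]^2=k_v^4$. For $\re s\geq1$ we define
\[
\Theta_\ff(\Phi;\y,s)=|\tau|^{-s}\int_{k_v[\iota]}\Phi(t\uu)\,|\Nm t|^{s-1}\dif t.
\]
This depends only on $\y$, and scaling $\y$ by $a\in k_v^\times$ multiplies it by $|a|^{-s}$. In this section Fourier transforms are taken with respect to $\psi_v(\langle\uu,\w\rangle)$, where $\langle\uu,\w\rangle$ is the coefficient of $\iota$ in $u_1w_2-u_2w_1$. In coordinates this is the standard symplectic form on $k_v^4$, whatever the value of $\alpha$. Note that $\langle t\uu,\w\rangle=\langle\uu,t\w\rangle$.

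\begin{lemma}\label{l:change}
Let $\ff$ and $\ff'$ be frames over $k_v$, and let $\Phi'$ be a Schwartz--Bruhat function. Then there are a Schwartz--Bruhat function $\Phi$ and a function $e(s)=e_0e_1^s$, with $e_0,e_1>0$, such that
\begin{align*}
\Theta_{\ff'}(\Phi';\y,s)&=e(s)\Theta_\ff(\Phi;\y,s)&&(\re s\geq1),\\
\Big|\frac{\mu'\alpha'}{\mu\alpha}\Big|^{s-1}\Theta_{\ff'}(\hat{\Phi'};\y,2-s)&=e(s)\Theta_\ff(\hat\Phi;\y,2-s)&&(\re s\leq1).
\end{align*}
\end{lemma}

\begin{proof}
Use $L$ to identify $k_v^4$ with the Hermitian matrices. The first two columns of $L'$ are then $\tau\mathbf a\mathbf a^*$ and $\tau'\mathbf b\mathbf b^*$, where $g=(\mathbf a,\mathbf b)\in\mathrm{GL}_2(k_v[\iota])$. Their orthogonal complement consists of the matrices $\tau(\bar z\mathbf a\mathbf b^*+z\mathbf b\mathbf a^*)$ with $z\in k_v[\iota]$. After rescaling $\mathbf b$, the third column corresponds to $z=1$. Comparing values of $Q_\x$, we find that $\tau'=\tau$ and $\mu'=\mu\tau^2\Nm\det g$. We also find that the fourth column corresponds to $z=r\iota$, where $r\in k_v^\times$ and $r^2\alpha=\alpha'$. Identifying $\iota'$ with $r\iota$, we obtain $L'[\uu]'=\tau L[g\uu]$.

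Define $\Phi(g\uu)=\Phi'(\uu)$. The measures on $k_v[\iota]$ attached to the two frames satisfy $\dif t=|r|\dif't$. So the first identity holds with $e(s)=|\tau|^s/|r|$. Put $m=r\det g$. Then $\langle g\uu,g\w\rangle=\langle\uu,m\w\rangle'$, and the map $\uu\mapsto g\uu$ from primed to unprimed coordinates has Jacobian $|\Nm m|$. Thus $\hat\Phi(g\w)=|\Nm m|\,\hat{\Phi'}(m\w)$, and so
\[
e(2-s)\Theta_\ff(\hat\Phi;\y,2-s)=|\Nm m|^{s-1}\Theta_{\ff'}(\hat{\Phi'};\y,2-s).
\]
The second identity follows, since $\tau^2\Nm m=\mu'\alpha'/(\mu\alpha)$.
\end{proof}

We call a frame over $k_v$ \emph{bounded} if the entries of $L$ are $O(1)$, if $|\alpha|\leq1$, and if
\begin{equation}\label{eq:bounded}
|\mu\alpha|\asymp|\Delta(\x)|/\|\x\|^3.
\end{equation}
For $v\notin S$ we require that $L$ is integral and that \eqref{eq:bounded} is an equality.

\begin{lemma}\label{l:local}
Let $\ff$ be bounded, and suppose that $|\Phi(\uu)|\leq\max(1,\|\uu\|)^{-13}$. Then, uniformly in $v$, we have $\Theta_\ff(\Phi;\y,s)\ll\|\y\|^{-\sigma}$ for $1\leq\sigma=\re s\leq6$.
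\end{lemma}

\begin{proof}
We may suppose that $\y=L\z$ with $\z=[\uu]$. The linear map $t\mapsto t\uu$ from $k_v^2$ to $k_v^4$ has columns $\uu$ and $\iota\uu$. Up to sign, its $2\times2$ minors are
\begin{equation}\label{eq:minors}
z_1,\quad z_2,\quad z_3,\quad z_3,\quad z_4,\quad\alpha z_4.
\end{equation}
Hence $\int\max(1,\|t\uu\|)^{-3}\dif t\ll\|\z\|^{-1}$. Moreover $|\Nm t|\,\|\z\|=\|[t\uu]\|\ll\|t\uu\|^2$. Since $2(\sigma-1)\leq10$, we obtain $\Theta_\ff\ll\|\z\|^{-\sigma}\ll\|\y\|^{-\sigma}$.
\end{proof}

\subsection{Decomposition of the local heights}
We now express the local heights through bounded frames. When $Q_\x$ is close to a cone, we use one frame for each possible distance to the vertex. For finite $v$, let $\OO_v$ be the valuation ring and let $\Phi_0$ be the indicator function of $\OO_v^4$. If $v\notin S$, then $\hat\Phi_0=\Phi_0$.

\begin{lemma}\label{l:good}
Let $v\notin S$, let $|\Delta(\x)|/\|\x\|^4=q^{-a}$ and let $m=\lfloor a/2\rfloor$. Then there are bounded frames $\ff_0,\dots,\ff_m$ and entire functions $\gamma_j(s)$, which are $O(1)$ for $\re s\geq1$, such that
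\[
\|\y\|^{-s}=\sum_{j=0}^m\gamma_j(s)\Theta_{\ff_j}(\Phi_0;\y,s).
\]
For $\ff_0$ one may take any bounded frame with $L\in\mathrm{GL}_4(\OO_v)$. If $m=0$, then $\gamma_0(s)=\zeta_{K,v}(1)/\zeta_{K,v}(s)$.
\end{lemma}

\begin{proof}
We may scale so that $\|\x\|=1$. Over $\OO_v$ the form $Q_\x$ can be diagonalised with three unit coefficients, and a unimodular ternary form is isotropic. So there is a bounded frame $\ff_0=(L,\mu,\alpha)$ with $L\in\mathrm{GL}_4(\OO_v)$. For any such frame $|\alpha|=q^{-a}$. Let $\varpi$ be a uniformiser. For $0\leq j\leq m$ put
\[
\ff_j=\big(L\operatorname{diag}(\varpi^j,\varpi^j,\varpi^j,1),\ \varpi^{2j}\mu,\ \varpi^{-2j}\alpha\big),\qquad O_j=\OO_v[\iota/\varpi^j].
\]
These frames are bounded. By homogeneity we may assume that $\y=L\z$ with $\z=[\uu]$. Then
\[
\Theta_j:=\Theta_{\ff_j}(\Phi_0;\y,s)=q^{-j(s+1)}\int_{t\uu\in O_j^2}|\Nm t|^{s-1}\dif t.
\]
By symmetry we may assume that $|z_1|\geq|z_2|$. Put $P_j=\max(q^j|z_1|,|z_4|)$. Since $z_3^2=z_1z_2+\alpha z_4^2$, this is the norm of $\y$ in the coordinates of $\ff_j$. In particular $P_0=\|\y\|$.

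For $j<m$, the ring $O_j$ is local, with maximal ideal $\varpi O_{j+1}$. The $t$ with $t\uu\in(\varpi O_{j+1})^2$ contribute $q^{1-s}\Theta_{j+1}$ to $\Theta_j$. For the remaining $t$ we must have $tu_1\in O_j^\times$. Such $t$ exist exactly when $z_1\neq0$ and $u_2/u_1=(z_3+z_4\iota)/z_1\in O_j$, that is, when $|z_4|\leq q^j|z_1|$. Since $O_j^\times$ has measure $q^j(1-q^{-1})$, we obtain
\[
\Theta_j-q^{1-s}\Theta_{j+1}=(1-q^{-1})P_j^{-s}\,\mathbf 1_{|z_4|\leq q^j|z_1|}=\frac{1-q^{-1}}{1-q^{-s}}\big(P_j^{-s}-P_{j+1}^{-s}\big).
\]

The order $O_m$ is maximal. So some invertible multiple of $\uu$ generates a free direct summand of $O_m^2$. For this multiple the minors \eqref{eq:minors}, computed in the frame $\ff_m$, are coprime. It follows that $\Theta_m=P_m^{-s}\zeta_{K,v}(s)/\zeta_{K,v}(1)$. Summing over $j$ gives
\[
P_0^{-s}=\frac{1-q^{-s}}{1-q^{-1}}\sum_{j<m}(\Theta_j-q^{1-s}\Theta_{j+1})+\frac{\zeta_{K,v}(1)}{\zeta_{K,v}(s)}\Theta_m.\qedhere
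\]
\end{proof}

\begin{lemma}\label{l:bad}
Let $v\in S$. There are $O(\log2X)$ bounded frames $\ff_j$, and Schwartz--Bruhat functions $\Phi_{j,s}$ that vanish at $\mathbf0$ and depend holomorphically on $s$, such that
\[
\tilde h_v(x,y)^{-s/2}\|\y\|^{-s}=\sum_j\Theta_{\ff_j}(\Phi_{j,s};\y,s).
\]
For $-4\leq\re s\leq6$ the $\Phi_{j,s}$ are $O(1)$ and are supported in a fixed compact set. If $v$ is finite, they are invariant under a fixed open subgroup. If $v$ is archimedean, their derivatives of order $i$ are $O_i(U^i(1+|s|)^i)$.
\end{lemma}

\begin{proof}
Scale so that $\|\x\|=1$. The product formula gives $|\Delta(\x)|\gg X^{-4}$. We say that a substitution is \emph{tame} if it and its inverse have entries $O(1)$. We say that a function is \emph{uniformly smooth} if its derivatives of each order are $O(1)$ or, for finite $v$, if it is bounded and locally constant at a fixed scale.

Completing squares with a largest pivot gives a tame substitution taking $Q_\x$ to $\sum a_iy_i^2$, where $|a_1|\geq\dots\geq|a_4|$. All members of the pencil have rank at least $3$. By compactness, $|a_1|\asymp|a_3|\asymp1$ and $|a_4|\asymp|\Delta(\x)|$. On the quadric we have
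\[
|a_4|^{1/2}\ll\|(y_1,y_2,y_3)\|/\|\y\|\leq1.
\]
Take a smooth dyadic partition of unity in this ratio, or separate its values if $v$ is finite. There are $O(\log2X)$ pieces. On a given piece the ratio is $\asymp|g|$ for some $g\in k_v^\times$. Substitute $\y=(gw_1,gw_2,gw_3,w_4)$. The form becomes $g^2Q'(\w)$, where
\[
Q'(\w)=a_1w_1^2+a_2w_2^2+a_3w_3^2+a_4g^{-2}w_4^2
\]
has coefficients $O(1)$. On the piece we have $\|(w_1,w_2,w_3)\|\asymp\|\w\|\asymp\|\y\|$. So the cut-off is uniformly smooth in $\w$ for $\|\w\|\asymp1$, and $\|\nabla Q'(\w)\|\asymp\|\w\|$.

Subdivide further, using a fixed partition of unity on the projective $\w$-space whose members are supported in small balls. For each ball that meets the piece, choose a zero $\w_0$ of $Q'$ in the intersection, with $\|\w_0\|=1$. Since $\|\nabla Q'(\w_0)\|\asymp1$, we can extend $\w_0$ to a hyperbolic pair of bounded size. Diagonalising the orthogonal complement gives a tame substitution that sends $(1,0,0,0)$ to $\w_0$ and turns $Q'$ into $z_1z_2+b_3z_3^2+b_4z_4^2$, with $|b_3|\geq|b_4|$. As $Q'$ has a $3\times3$ minor of size $\gg1$, we have $|b_3|\asymp1$. Comparing determinants gives $|b_4|\asymp|a_4g^{-2}|$.

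Rescaling $z_2$ and composing all the substitutions gives a frame $\ff_j=(L,-b_3g^2,-b_4/b_3)$, which is bounded. These bounds do not depend on the radius of the balls. If the radius is small enough, then $|z_1|\asymp\|\z\|\asymp\|L\z\|$ on the support of the corresponding cut-off $\chi_j$.

Each point of this support is therefore represented by $\y(b)=L[(1,b)]$ for some $b\in k_v[\iota]$, with $\|b\|\ll1$ and $\|\y(b)\|\asymp1$. Moreover $\chi_j(\y(b))$ is uniformly smooth in $b$. Let $\phi$ be a uniformly smooth function on $k_v[\iota]$, supported so close to $1$ that $|\Nm t|\asymp1$ there, with $\int\phi(t)|\Nm t|^{-1}\dif t=1$. Put
\[
\Phi_{j,s}(\uu)=\phi(u_1)\,|\Nm u_1|^{-s}\,\chi_j(\y(b))\,\tilde h_v(x,\y(b))^{-s/2}\,\|\y(b)\|^{-s},\qquad b=u_2/u_1.
\]
Then $\Theta_{\ff_j}(\Phi_{j,s};\y,s)=\chi_j(y)\tilde h_v(x,y)^{-s/2}\|\y\|^{-s}$. The remaining assertions follow from the chain rule.
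\end{proof}

\subsection{The functional equation}
Let $S_x$ be the union of $S$ with the places at which $|\Delta(\x)|_v<\|\x\|_v^4$. Let $\zeta_K^*(s)=\prod_{v\notin S_x}\zeta_{K,v}(s)$. For each $v\in S_x$ take a bounded frame $\ff_v$ and a Schwartz--Bruhat function $\Phi_v$. For $\re s>4$ put
\begin{equation}\label{eq:F}
F(\Phi;s)=\zeta_K^*(s)\sum_{y\in V_x(k)}\prod_{v\in S_x}\Theta_{\ff_v}(\Phi_v;\y,s)\prod_{v\notin S_x}\|\y\|_v^{-s}.
\end{equation}
By the product formula, the summand does not depend on the representative $\y\in k^4$.

\begin{lemma}\label{l:fe}
Suppose that $\Phi_v(\mathbf0)=0$ for some $v$. Then $(s-2)F(\Phi;s)$ is entire. In a vertical strip it is bounded by $1+|s|$ times a continuous seminorm of $\Phi$, which may depend on $x$. There is a number $\Lambda\asymp X^3$, depending only on the frames, such that
\[
F(\Phi;s)=\Lambda^{1-s}F(\hat\Phi;2-s).
\]
\end{lemma}

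\begin{proof}
Fix a frame $\ff=(L,\mu,\alpha)$ over $k$, and identify $k[\iota]$ with $K$. For $v\notin S_x$ take $\Phi_v=\Phi_0$, and let $\ff_v$ be the frame in Lemma~\ref{l:good}. We can take $\ff_v=\ff$ for almost all $v$. For $v\notin S_x$ we then have $\zeta_{K,v}(s)\|\y\|_v^{-s}=\zeta_{K,v}(1)\Theta_{\ff_v}(\Phi_0;\y,s)$.

Apply Lemma~\ref{l:change} at the finitely many places where $\ff_v\neq\ff$. This produces a Schwartz--Bruhat function $\Phi^\natural$ on $\mathbf A_K^2$ and a factor $e(s)=e_0e_1^s$. The map $\uu\mapsto L[\uu]$ identifies $\PP^1(K)$ with $V_x(k)$. Thus $F(\Phi;s)=e(s)\mathcal E(\Phi^\natural;s)$, where
\[
\mathcal E(\Phi^\natural;s)=\int_{\mathbf A_K^\times/K^\times}|t|^s\sum_{\uu\in K^2\setminus\{\mathbf0\}}\Phi^\natural(t\uu)\dif^\times t
\]
for a suitable Haar measure. In the same way, for $\re s<-2$,
\[
\Lambda^{1-s}F(\hat\Phi;2-s)=e(s)\mathcal E(\hat{\Phi^\natural};2-s),\qquad\Lambda=\prod_v|\mu_v\alpha_v|_v^{-1}.
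\]
Here we used the product formula for $\mu\alpha$. By \eqref{eq:bounded} we have $\Lambda\asymp X^3$.

Poisson summation on $K^2=k^4$ gives $\sum_\uu\Phi^\natural(t\uu)=|t|^{-2}\sum_\uu\hat{\Phi^\natural}(t^{-1}\uu)$. We split the integral at $|t|=1$, as in Tate's thesis \cite{Tate}. This expresses $\mathcal E(\Phi^\natural;s)$ as the sum of two entire integrals over $|t|\geq1$ and a constant multiple of $\hat{\Phi^\natural}(\mathbf0)/(s-2)-\Phi^\natural(\mathbf0)/s$. The expression is unchanged under $(\Phi^\natural,s)\mapsto(\hat{\Phi^\natural},2-s)$. Since $\Phi^\natural(\mathbf0)=0$, the lemma follows.
\end{proof}

\subsection{Proof of Proposition \ref{p:quad}}
Consider the height zeta function
\[
\mathcal Z(s)=\sum_{y\in V_x(k)}\tilde h(x,y)^{-s/2}H(y)^{-s}.
\]
We have $\prod_{v\notin S}\|\x\|_v^4/|\Delta(\x)|_v\ll X^4$. Hence Lemmas~\ref{l:good} and \ref{l:bad} and the divisor bound give
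\begin{equation}\label{eq:Z}
\mathcal Z(s)=\zeta_K^*(s)^{-1}\sum_i\gamma_i(s)F_i(s).
\end{equation}
There are $O(X^\ve)$ terms, and the $\gamma_i$ are entire and $O(X^\ve)$ for $\re s\geq1$. Each $F_i(s)$ has the form $F(\Phi_s;s)$, with $\Phi_s$ holomorphic in $s$. By Lemma~\ref{l:fe}, $F_i$ is holomorphic apart from a possible simple pole at $2$, and it has polynomial growth for $-4\leq\re s\leq6$. Note also that $\zeta_K^*(s)^{\pm1}\ll1$ for $\re s\geq1+\ve$.

Fix $i$ and put $Y_0=X^{3/2}$. By \eqref{eq:F} we have $F_i(w)=\sum_ya_y(w)$ on the line $\re w=6$. By the functional equation we have $F_i(w)=\sum_yb_y(w)$ on the line $\re w=-4$. The individual terms $a_y$ and $b_y$ are holomorphic for $\re w>1$ and $\re w<1$ respectively. We bound them by Lemma~\ref{l:local}, integrating by parts $13n_v$ times at each archimedean place to estimate the Fourier transforms. Writing $\sigma=\re w$, we find that $Y_0^{w-1}a_y(w)$ for $1+\ve\leq\sigma\leq6$, and $Y_0^{w-1}b_y(w)$ for $-4\leq\sigma\leq1-\ve$, are both
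\begin{equation}\label{eq:ab}
\ll X^\ve\big(U(1+|w|)\big)^{13n}\,\frac1{H(y)}\Big(\frac{Y_0}{H(y)}\Big)^{|\sigma-1|}.
\end{equation}

Let $\re s=1+\ve$, and consider
\[
\frac1{2\pi i}\Big(\int_{(6)}-\int_{(-4)}\Big)F_i(w)Y_0^{w-1}G(w)\dif w,
\]
with either $G(w)=e^{(w-2)^2}$ or $G(w)=e^{(w-s)^2}\frac{w-2}{(s-2)(w-s)}$. In the first case this equals $Y_0\operatorname{Res}_{w=2}F_i(w)$. In the second it equals $Y_0^{s-1}F_i(s)$. We integrate term by term. If $H(y)>Y_0$ we leave the contours in place. If $H(y)\leq Y_0$ we move them to $\sigma=1+2\ve$ and $\sigma=1-\ve$ respectively, crossing no poles. By \eqref{eq:ab} and \eqref{eq:Z},
\begin{equation}\label{eq:Zbound}
\operatorname{Res}_{w=2}\mathcal Z(w)\ll U^{13n}X^{-3/2+O(\ve)}\cR(x),\qquad
\mathcal Z(s)\ll(U|s|)^{13n}X^{O(\ve)}\cR(x).
\end{equation}

Let $W^*(z)=\int_0^\infty W(u)u^{z-1}\dif u$. For $1/2\leq\re z\leq3$ and $J\geq0$ we have $W^*(z)\ll_J|z|^{-1}(U/|z|)^J$. The sum in the proposition is
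\[
\frac1{4\pi i}\int_{(6)}W^*(s/2)\mathcal Z(s)Y^s\dif s.
\]
We move the contour to $\re s=1+\ve$ and apply \eqref{eq:Zbound}. This proves the proposition, with $\kappa_x=\frac12W^*(1)\operatorname{Res}_{w=2}\mathcal Z(w)$.\qed

\section{Upper bounds for $\#\cM(X,Y)$}\label{s:upper}

Our first bound is efficient when $X$ is large. It also shows that few points lie close to $E$, which is why no hypothesis on $Z(k_v)$ is needed.

\begin{lemma}\label{l:upper}
Let $X,Y\geq1$, let $0<\vartheta_v\ll1$ for $v\in S$, and put $\vartheta=\prod\vartheta_v$. The number of $(x,y)\in V(k)\setminus E$ with $H(x)\sim X$, $H(y)\sim Y$ and $\theta_v(y)\asymp\vartheta_v$ for all $v\in S$ is
\[
\ll\vartheta^{1/3}Y^\ve\big(XY^2+Y^4X^{-2}\big).
\]
Consequently $\#\cM(X,Y)\ll Y^\ve(XY^2+Y^4X^{-2})$.
\end{lemma}

\begin{proof}
By \eqref{eq:Hx} we have $\N\fd(y)\asymp D=\vartheta Y^2/X$, so we may assume that $D\gg1$. Choose $t\in k_S^\times$ with $|t|_S=1/Y$. By the unit theorem, each point has a primitive representative $\y$ with $\|t\y\|_v\asymp1$ and $\|\bQ(t\y)\|_v\ll\vartheta_v$ for all $v\in S$.

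Put $r_v=\vartheta_v^{2/3}$. Convolve the indicator function of $\{\z\in k_v^4:\|\z\|_v\asymp1,\ \|\bQ(\z)\|_v\ll r_v\}$ with a fixed non-negative kernel of compactly supported Fourier transform, rescaled to width $\asymp r_v$. Take the product over $v\in S$. For suitable constants this gives $\Psi\geq0$ with $\Psi(t\y)\gg1$ at our points. Its transform is supported on $\|\boldsymbol\xi\|_v\ll1/r_v$, and \eqref{eq:tube} gives $|\hat\Psi|\leq\int\Psi\ll\vartheta^{4/3}$.

We sum \eqref{eq:poisson} over $\N\fd\asymp D$. The non-zero frequencies lie in a box of size $C\asymp D/(Y\vartheta^{2/3})\ll Y$. By \eqref{eq:nu} and Lemma~\ref{l:A}(iii), the number of points is
\[
\ll\vartheta^{4/3}Y^{4+\ve}\Big(\frac1D+\frac{C^4}{D^2}\Big)\ll Y^\ve\big(\vartheta^{1/3}XY^2+\vartheta^{2/3}Y^4X^{-2}\big).
\]
The last assertion follows by summing over dyadic ranges.
\end{proof}

\begin{lemma}\label{l:R}
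We have $\sum_{H(x)\sim X}\cR(x)\ll X^{5/2+\ve}$.
\end{lemma}

\begin{proof}
There are $O(X^2)$ points $x$, and $\sum_{y\in Z(k)}H(y)^{-1}$ converges by N\'eron's theorem. So the points of $E$ contribute $O(X^2)$. By Lemma~\ref{l:upper}, the other points with $H(y)\sim Y$ contribute
\[
\ll Y^\ve\big(XY+Y^3X^{-2}\big)\min(1,X^{3/2}/Y)^5.
\]
It remains to sum over dyadic $Y$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:upper}]
If $Y\leq X^{3/2}$, then Lemma~\ref{l:upper} suffices. Suppose that $Y>X^{3/2}$. By N\'eron's theorem there are $O(X^\ve)$ points $x$ with $H(x)\sim X$ and $\Delta(\x)$ a square. By Lemma~\ref{l:crude} they contribute $O(Y^{2+\ve})$. To the other fibres we apply Proposition~\ref{p:quad}, with $U=1$ and with $Y$ replaced by a constant multiple. By Lemma~\ref{l:R} they contribute
\[
\ll Y^\ve\big(X^{-3/2}Y^2+Y\big)X^{5/2}\ll XY^{2+\ve}.\qedhere
\]
\end{proof}

\section{Asymptotics via Poisson summation}\label{s:large}

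In this section we prove Proposition~\ref{p:N1}. The parameters are those of \eqref{eq:par}, and $B\asymp B_0$.

\subsection{First reductions}
Points with $H(x)\geq T$ and height $O(B)$ have $H(y)^2\ll B/T$. By Lemma~\ref{l:crude} and N\'eron's theorem, $O(B^{1+\ve}/T)$ of them have $\Delta(\x)$ a square. So we may extend the sum $N_1(B)$ to all $y\in\PP^3(k)\setminus Z$.

Take a smooth dyadic partition of unity in $\theta_v$ for each archimedean $v$, and separate the values of $\theta_v$ for each finite $v\in S$. This gives functions $\chi_{\bt}(y)$, indexed by $\bt=(\vartheta_v)_{v\in S}$ and supported where $\theta_v\asymp\vartheta_v$. If $X\gg T$ and $XY^2\ll B$, then $XY^2+Y^4X^{-2}\ll B^{1+4\eta}$. By Lemma~\ref{l:upper}, the indices with $\vartheta=\prod\vartheta_v<B^{-15\eta}$ therefore contribute $O(B^{1-\eta+\ve})$.

There remain $O(B^\ve)$ indices, and we fix one of them. By \eqref{eq:Hx} its contribution is $N_{\bt}=\sum_yG(\fd(y);H(y),y)$, where
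\[
G(\fd;r,y)=\chi_{\bt}(y)\,W\Big(\frac{r^4\theta_S(y)\tilde h(y)}{B\,\N\fd}\Big)W_0\Big(\frac{r^2\theta_S(y)}{T\,\N\fd}\Big).
\]
On the support of $G$ we have
\begin{equation}\label{eq:supp}
T\ll r^2\ll B/T,\qquad\N\fd\ll B/T^2.
\end{equation}
We apply M\"obius inversion, first to the condition $\fd(y)=\fd$ and then to the primitivity of $\y$. This gives
\begin{equation}\label{eq:mob}
N_{\bt}=\sum_{\substack{\fd,\fe,\fl\\(\fl,\fd\fe)=1}}\mu(\fe)\mu(\fl)\,\Sigma_{\fd,\fe,\fl},\qquad
\Sigma_{\fd,\fe,\fl}=\sum_{\y\in(\OO^4\setminus\{\mathbf0\})/\OO^\times}f_{\fd\fe}(\y)\,G(\fd;\N\fl\,\|\y\|_S,y).
\end{equation}

Consider a non-zero term. Let $\fl=(\ell)$, and let $\fm$ be the ideal generated by the coordinates of $\ell\y$. Then $y\notin Z$, $\fl\mid\fm$ and $\fd\fe\mid\fd(y)$. Also $\N\fl\,\|\y\|_S=\N\fm\,H(y)$. So the point of $V$ above $y$ has height $O(B/(\N\fe\,\N\fm^4))$. This point and $\fm$ determine the term up to $O(B^\ve)$ possibilities. By Theorem~\ref{t:upper}, the terms with $\N\fe>B^\eta$ or $\N\fl>B^\eta$ contribute
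\[
\ll B^{1-\eta+\ve}\sum_\fm\N\fm^{-4}+B^{1+\ve}\sum_{\N\fm>B^\eta}\N\fm^{-4}\ll B^{1-\eta+\ve}.
\]
We may therefore assume that $\N\fe,\N\fl\leq B^\eta$.

\subsection{Application of the level of distribution}
Put $\dif^\times t=\prod_{v\in S}\dif t_v/|t_v|_v$. Under $t\mapsto|t|_S$, the induced measure on $k_S^\times/\OO^\times$ maps to $\kappa_S\dif r/r$; this is the class number formula \cite{Tate}. We also have the polar decomposition
\begin{equation}\label{eq:polar}
\int_{k_v^4}f(\z)\dif\z=\int_{\PP^3(k_v)}\int_{k_v^\times}f(t\y)\|t\y\|_v^4\,\frac{\dif t}{|t|_v}\dif\omega_v(y).
\end{equation}
Choose $\phi_v\in C_c^\infty(\RR_{>0})$ with $\int\phi_v(|t|_v)\dif t/|t|_v=1$, and put $\phi(\z)=\prod_{v\in S}\phi_v(\|\z\|_v)$. Unfolding the action of the units gives
\[
\Sigma_{\fd,\fe,\fl}=\int_{k_S^\times/\OO^\times}\sum_{\y\in\OO^4}f_{\fd\fe}(\y)\Psi(t\y)\dif^\times t,\qquad
\Psi(\z)=\phi(\z)\,G(\fd;Y\N\fl\,\|\z\|_S,z).
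\]
Here $Y=1/|t|_S$, and $z$ is the image of $\z$ in $\PP^3(k_S)$. By \eqref{eq:supp}, only the range $B^{1/8-2\eta}\ll Y\ll B^{3/8+\eta/2}$ contributes, and it has measure $O(\log B)$.

The function $\Psi$ is $(R_v)$-regular, with $R_v\asymp U^{n_v}/\vartheta_v$ for archimedean $v$ and $R_v\asymp1/\vartheta_v$ for finite $v\in S$. Indeed, $\|\z\|_v\asymp1$ and $\|\bQ(\z)\|_v\asymp\vartheta_v$ on its support. At an archimedean place, the derivatives of order $j\geq1$ of the logarithms of $\|\z\|_v$, $\theta_v$ and $\tilde h_v$ are therefore $O(U^{j-1}\vartheta_v^{-j/n_v})$, and the chain rule applies. At a finite place these functions are locally constant at scale $\asymp\vartheta_v$. In particular $R\ll B^{16\eta}$.

For each $\fe$, $\fl$ and $t$ we apply Proposition~\ref{p:level} to the moduli $\fd\fe$, which have norm $O(B^{1/2+3\eta})$. There are $O(B^{2\eta})$ pairs $(\fe,\fl)$. The total error is
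\[
\ll B^{2\eta+64\eta+\ve}\,B^{(2-\delta)(1/2+3\eta)}\,B^{\delta(3/8+\eta/2)}\ll B^{1+72\eta-\delta/8+\ve}\ll B^{1-\eta},
\]
since $\delta/8>86\eta$.

By \eqref{eq:polar}, the main term for $\Sigma_{\fd,\fe,\fl}$ is $\kappa_S\,\nu(\fd\fe)\,\N\fl^{-4}I_{\bt}(\fd)$, where
\[
I_{\bt}(\fd)=\int_{\PP^3(k_S)}\int_0^\infty G(\fd;r,y)\,r^3\dif r\dif\omega_S(y).
\]
By \eqref{eq:tube} we have $I_{\bt}(\fd)\ll\vartheta B\,\N\fd$. In view of \eqref{eq:nu} and \eqref{eq:supp}, we may restore all $\fe$, $\fl$ and $\bt$ in the main term at a cost of $O(B^{1-\eta+\ve})$. We conclude that
\begin{equation}\label{eq:N1}
N_1(B)=\kappa_S\sum_\fd\sigma(\fd)\sum_{\bt}I_{\bt}(\fd)+O(B^{1-\eta+\ve}),
\end{equation}
where
\[
\sigma(\fd)=\sum_{\substack{\fe,\fl\\(\fl,\fd\fe)=1}}\frac{\mu(\fe)\mu(\fl)\nu(\fd\fe)}{\N\fl^4}
=\prod_{\fp\nmid\fd}\big(1-q^{-4}-\nu(\fp)\big)\prod_{\substack{\fp^j\|\fd\\ j\geq1}}\big(\nu(\fp^j)-\nu(\fp^{j+1})\big).
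\]

\subsection{Evaluation of the main term}
If $\fp^j\|\fd$ with $j\geq0$, the factor of $\sigma(\fd)$ at $\fp$ is the volume of the set of primitive $\y\in\OO_\fp^4$ with $\theta_\fp(y)=q^{-j}$. By \eqref{eq:polar}, for $\re s>0$,
\[
\sum_\fd\sigma(\fd)\N\fd^{1-s}=\prod_\fp\Big(1-\frac1q\Big)\int\theta_\fp^{s-1}\dif\omega_\fp.
\]
By \eqref{eq:nu}, the factor at $\fp$ is $1+q^{-1-s}+O(q^{-5/4})$ for $\re s\geq-1/4$. So the series is $\zeta_\OO(1+s)$ times an Euler product that converges absolutely in this half-plane. The value of this product at $s=0$ is the number $\mathfrak S>0$ in \eqref{eq:c}.

The Mellin transform of $u\mapsto W_0(u^{-1/2})$ decays rapidly, and its only pole is at $0$, with residue $1$. Moving the contour to $\re s=-1/4$, we obtain
\[
\mathcal K(\xi):=\sum_\fd\sigma(\fd)\,\N\fd\;W_0\big((\xi/\N\fd)^{1/2}\big)=\kappa_S\mathfrak S\log\xi+b_0+O(\xi^{-1/4})
\]
for all $\xi>0$, with a constant $b_0$. Substituting $u=r^4\theta_S\tilde h/(B\,\N\fd)$, we find that the main term in \eqref{eq:N1} is
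\[
\frac{\kappa_SB}4\int_{\PP^3(k_S)}\int_0^\infty W(u)\,\mathcal K\Big(\frac{uB\theta_S}{\tilde hT^2}\Big)\dif u\,\frac{\dif\omega_S}{\theta_S\tilde h}.
\]
By \eqref{eq:tube}, the function $\theta_S^{-5/4}$ is integrable. Hence this expression equals
\[
c(\tilde h)\Big(\int_0^\infty W\Big)B\log B+b_1B+O\big(B(B/T^2)^{-1/4}\big),
\]
where $b_1$ depends on $T$, $W$ and $\tilde h$, but not on $B$. The error is $O(B^{7/8})$. This proves Proposition~\ref{p:N1}.

\section{Asymptotics via the quadric fibration}\label{s:small}

We turn to Proposition~\ref{p:N2}. Only points with $H(x)\leq2T$ occur in $N_2(B)$. By N\'eron's theorem, $E$ contains $O(T^2B^\ve)$ such points of height $O(B)$. So we may sum over all of $V_x(k)$, for each $x$ with $\Delta(\x)$ not a square.

We apply Proposition~\ref{p:quad} with $Y^2=B/H(x)$. The main terms add up to $b_2B$, where
\[
b_2=\sum_{\Delta(\x)\text{ non-square}}\Big(1-W_0\Big(\frac{H(x)}T\Big)\Big)\frac{\kappa_x}{H(x)}
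\]
does not depend on $B$. By Lemma~\ref{l:R}, the error terms with $H(x)\sim X$ add up to
\[
\ll U^{26n}B^\ve(B/X)^{1/2}X^{5/2}.
\]
Summing over dyadic $X\ll T$ gives $O(U^{26n}B^{1-2\eta+\ve})$. By \eqref{eq:par} this is $O(B^{1-\eta+\ve})$, as required.

\section{The secondary term and the leading constant}\label{s:final}

We first identify the constant in \eqref{eq:c}.

\begin{proposition}\label{p:peyre}
The number $c(h)$ is Peyre's constant $c_V$.
\end{proposition}

\begin{proof}
The predicted constant is $\alpha(V)\beta(V)\tau(V)$; see \cite{Peyre,BT}. The Galois action on $\Pic\bar V\cong\mathbb Z^2$ is trivial, so $\beta(V)=1$. Let $H_1$ and $H_2$ be the two hyperplane classes. Then $-K_V=H_1+2H_2$ and $E=2H_2-H_1$. The classes $H_1$ and $E$ are effective but not big, so they span the effective cone. Hence
\[
\alpha(V)=\int_{0\leq t_1\leq2t_2}e^{-t_1-2t_2}\dif t_1\dif t_2=\frac14.
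\]

The canonical section of $\OO_V(E)=\OO_V(-1,2)$ is $Q_2(\y)/x_1=Q_1(\y)/x_2$, and its standard norm is $\theta_v$. Since $-K_V=4H_2-E$, the local Tamagawa measure attached to $H$ is $\omega_v/(\theta_vh_v)$ on $V\setminus E\cong\PP^3\setminus Z$. The variety $V$ is rational, so it satisfies weak approximation. The convergence factors come from $\zeta_\OO(s)^2$. Therefore
\[
\tau(V)=\kappa_S^2\,\mathfrak S\prod_{v\in S}\int\frac{\dif\omega_v}{\theta_vh_v},
\]
and the result follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:main}]
Put $\tilde N=N_1+N_2$ and $b(B_0)=b_1+b_2$. We have $c(\tilde h)\int W=c_V+O(1/U)$. By Propositions~\ref{p:N1} and \ref{p:N2},
\[
\tilde N(B)=c_VB\log B+b(B_0)B+O(B^{1+\ve}/U)\qquad(B_0/2\leq B\leq4B_0).
\]
Theorem~\ref{t:upper} shows that $b(B_0)\ll B_0^\ve$. For a suitable constant $A$ we have
\[
\tilde N((1-A/U)B)\leq N_V(\Omega,B)\leq\tilde N((1+A/U)B).
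\]
Put $\gamma=10^{-9}/n$, which is less than $\eta/(30n)$. It follows that
\begin{equation}\label{eq:last}
N_V(\Omega,B)=c_VB\log B+b(B_0)B+O(B^{1-\gamma})\qquad(B_0\leq B\leq2B_0).
\end{equation}
Apply this at $B=2^{j+1}$, once with $B_0=2^j$ and once with $B_0=2^{j+1}$. We find that $b(2^{j+1})-b(2^j)\ll2^{-j\gamma}$. So $b(2^j)$ tends to a limit $c_V'$, and $b(2^j)=c_V'+O(2^{-j\gamma})$. Inserting this into \eqref{eq:last} completes the proof.
\end{proof}

\begin{proof}[Proof of Corollary \ref{c:main}]
On the compact space $V(k_v)$, a positive continuous function is a uniform limit of smooth functions if $v$ is archimedean, and of locally constant functions if $v$ is finite. So, for any $\ve>0$, a given anticanonical height lies between two Lipschitz heights whose ratio is at most $1+\ve$. The constant $c(h)$ depends continuously on the $h_v$ in the uniform topology. The corollary therefore follows from Theorem~\ref{t:main}.
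\end{proof}

\end{document}
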